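\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\op}{\mathrm{op}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\mathop{\mathrm{Re}}\nolimits}
\renewcommand{\Im}{\mathop{\mathrm{Im}}\nolimits}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Fibred links and semiholomorphic polynomials]{Fibred links and isolated singularities of semiholomorphic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a link in the $3$-sphere is fibred if and only if it is the link of an isolated critical point of a polynomial in $u$, $v$ and $\bar v$. Conjugating a single variable therefore suffices to realise all fibred links. This is a strong form of the conjecture of Benedetti and Shiota.
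\end{abstract}

\maketitle

\section{Introduction}

If a polynomial map $f:(\Rr^4,0)\to(\Rr^2,0)$ has an isolated critical point at the origin, then its link $f^{-1}(0)\cap\Ss^3_\epsilon$ is fibred, by a theorem of J.~Milnor \cite[Chapter 11]{M}. R.~Benedetti and M.~Shiota \cite{BS} conjectured that every fibred link occurs in this way. Examples are hard to find, since a generic map has a curve of critical points. Two sources of examples are classical:
\begin{enumerate}
\item Symmetry. E.~Looijenga \cite{L1} realised the fibred links with an antipodal symmetry, in particular $K\#K$ for a fibred knot $K$. The figure-eight knot, realised by B.~Perron \cite{Pe} and L.~Rudolph \cite{Ru}, and the squares of homogeneous braids \cite{B1} also have a symmetry of order two.
\item Complex geometry. For holomorphic germs $f,g$ without common branch, the multilink $L_f\cup-L_g$ is fibred exactly when $f\bar g$ has an isolated critical value \cite{P,PS}. A.~Bodin and A.~Pichon \cite{BP} showed that this also amounts to the semitameness of $f/g$. Here fibredness is the only obstruction, but only graph links are obtained.
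\end{enumerate}

Our purpose is to show that fibredness is the only obstruction for \emph{all} links, within a class of maps which remains close to complex geometry. A \emph{semiholomorphic polynomial} is an element of $\Cc[u,v,\bar v]$, seen as a map $\Cc^2\to\Cc$. B.~Bode \cite{B3} proved, refining \cite{AK}, that every link comes from such a polynomial if the critical point is only required to be isolated in the zero set. For isolated critical points, the best result we know of is \cite{B4}. It realises the braids obtained from certain symmetric braids by inserting bands, among them the $T$-homogeneous braids.

\begin{theorem}\label{th:main}
Let $L\subset\Ss^3$ be a fibred link. There exists a polynomial
$$f=u^N+a_1(v,\bar v)u^{N-1}+\dots+a_N(v,\bar v)$$
with an isolated critical point at the origin whose link is $L$.
\end{theorem}

A closed braid is \emph{P-fibred} if it is formed by the roots of a loop of monic polynomials whose argument is a fibration. The question whether every fibred link has this form goes back to Montesinos and Morton; see \cite{B2}, and \cite{BH}, \cite[Remark 2.2]{Pa} for partial answers. We need a positive answer with control on certain parities, and we obtain the following.

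\begin{theorem}\label{th:eq}
For a link $L\subset\Ss^3$ the following are equivalent:
\begin{enumerate}
\item $L$ is fibred;
\item $L$ is the closure of a P-fibred braid;
\item $L$ is the link of an isolated critical point of a polynomial map $\Rr^4\to\Rr^2$;
\item $L$ is the link of an isolated critical point of a semiholomorphic polynomial.
\end{enumerate}
\end{theorem}

Write $v=re^{\ii t}$. A polynomial is invariant under $(r,t)\mapsto(-r,t+\pi)$, so whatever its roots do at the time $t$ they must do again at the time $t+\pi$. This is the origin of the symmetry in the classical examples. We place the braid $L$ next to many unknotted braids, which perform the unwanted copies of its motion, one short piece each. The link of $f$ is the connected sum of all these braids.

Section \ref{sec:loops} presents $L$ by a loop of polynomials. Section \ref{sec:sym} finds the unknotted braids and arranges them along a real line, and Section \ref{sec:hyp} makes this arrangement algebraic. In Section \ref{sec:poly} we write down $f$ and check that its critical point is isolated. The construction gives no useful bound on $N$, and we do not claim that the fibration is given by the Milnor map $f/|f|$.

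\section{Fibred links and loops of polynomials}\label{sec:loops}

\subsection*{Monotone loops}

Throughout, $\Ss^1=\Rr/2\pi\Zz$. Let $n=n_++n_-+1$. Let $X$ be the set of triples $(g,p_+,p_-)$ of monic polynomials in $z$, of degrees $n,n_+,n_-$, such that:
\begin{itemize}
\item $g$ has simple roots and no term of degree $n-1$;
\item $g'=np_+p_-$, and $p_+$, $p_-$ are coprime.
\end{itemize}
This is a connected complex manifold on which $g$ is a local coordinate, and we denote the triple by $g$. It carries the involution $g^*(z)=(-1)^ng(-z)$. The values of $g$ at the roots of $p_+$ (resp.\ $p_-$) are its \emph{positive} (resp.\ \emph{negative}) critical values.

\begin{definition}
A smooth path in $X$ is \emph{monotone} if $\pm\Im\big(\dot g(w)/g(w)\big)>0$ at every root $w$ of $p_\pm$.
\end{definition}

So the positive critical values turn counterclockwise around $0$ and the negative ones clockwise. The condition on $\dot g$ defines an open convex cone. Hence corners can be smoothed, and a monotone path can be modified near one of its points so as to have any prescribed monotone germ there. The congruences $\dot g\equiv\pm\ii g \pmod{p_\pm}$, with $\deg\dot g\leq n-2$, define a monotone vector field $V$ on $X$, invariant under $*$. Its local flow $\Psi_a$ multiplies the critical values by $e^{\pm\ii a}$.

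The roots of a monotone loop $g:\Ss^1\to X$ form a P-fibred braid, and every P-fibred braid arises so after centring. Let $\pm b_\pm$ be the winding number of the resultant of $g$ and $p_\pm$, and let $\ell$ be that of the resultant of $p_+$ and $p_-$. A generic fibre of $\arg g$ consists of $n$ discs, $b_+$ positive bands and $b_-$ negative bands.

If $n_\pm\geq1$, then $X$ is the complement in an affine space of the three irreducible hypersurfaces defined by these resultants. Thus $(b_+,b_-,\ell)$ identifies $H_1(X;\Zz)$ with $\Zz^3$.

\begin{definition}
A \emph{trivial loop} is a monotone loop of class $(n_+,n_-,0)$.
\end{definition}

The fibre of a trivial loop is connected and has Euler characteristic $1$, so its closure is the unknot.

\subsection*{Existence of trivial loops}

The map sending a centred monic polynomial to its critical values is finite, and it is a covering over the configurations of distinct points \cite{L2}. The next operation is a variant of the inner loops of \cite{B4}.

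\begin{lemma}\label{lem:inner}
Consider a path in $X$ along which the critical values are distinct. Assume that one of them, $c$, stays in an open convex circular sector with vertex $0$ which contains no other. Without changing the ends of the path or the other critical values, one can make the derivative of $\arg c$ positive (or negative), adding $2\pi$ (or $-2\pi$) to its variation. The braid changes by a half twist along the arc which passes through the critical point and is mapped onto $[0,c]$.
\end{lemma}

\begin{proof}
Let $c$ move towards $0$ inside the sector, turn around $0$, and move out again. The old and the new paths of configurations are homotopic when $c$ is allowed to cross $0$, so their lifts have the same ends. When $c$ crosses $0$, two roots meet along the stated arc.
\end{proof}

\begin{lemma}\label{lem:triv}
Every point of $X$ has a neighbourhood $\mathcal N$ with the following property. For all $x,y\in\mathcal N$ there is a monotone path from $y$ to $x$ which completes every monotone path from $x$ to $y$ in $\mathcal N$ into a trivial loop.
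\end{lemma}

\begin{proof}
It suffices to find a trivial loop through the given point, and then to perturb its two ends.

Assume first that the critical values $c_j$ have distinct moduli. Choose small angles $\theta_j>0$, larger when $|c_j|$ is smaller. Turn each $c_j$, in its prescribed direction, from the offset $-\theta_j$ to the offset $\theta_j$. Then bring the $c_j$ back one at a time along the same arcs. Lemma \ref{lem:inner} applies to each return and replaces it by a forward turn. Each argument is now weakly monotone and non-constant on the return path. A small perturbation of the arguments gives a trivial loop.

In general, by finiteness, there is an analytic arc along which the critical values move radially, from the given point to a point as above. Follow this arc, then the trivial loop, then the arc backwards, and call the result $\gamma$. Let $a$ be a $C^1$-small function on $\Ss^1$, zero at the base point, with $a'>0$ on the two radial parts. After smoothing, $\Psi_{a(t)}\gamma(t)$ is a trivial loop.
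\end{proof}

A \emph{chain} is a sequence of points of $X$ in which consecutive points are distinct and lie on a common trivial loop. By Lemma \ref{lem:triv}, for $a>0$ small all points near $x$ are one step away from $\Psi_a(x)$. A step can also be split into two. Since $X$ is connected, any two points are joined by chains of every sufficiently large length.

\subsection*{Adding a strand}

\begin{lemma}\label{lem:strand}
Let $g$ be a monotone path or loop, and let $I$ be a closed interval on which its critical values are distinct and not real. Let $\lambda,\alpha$ be smooth real functions of $t$ such that $\lambda\neq0$ on $I$, $\alpha$ is $C^1$-small, and $\alpha'>0$ outside the interior of $I$. For $\eta>0$ small, put
$$G_t(y)=(\lambda y-1-\ii\alpha)\,\eta^n g_t(y/\eta).$$
After a modification of $G$ inside $I$ which keeps the leading coefficient, the arguments of all its critical values have derivatives bounded away from zero. The modification joins the new root to one of the others by a half twist along an arc which crosses the line $\Re y=1/(2\lambda)$ once.
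\end{lemma}

\begin{proof}
Put $\omega=1+\ii\alpha$. In the variable $y/\eta$, the polynomial $\eta^{-n}G$ tends to $-\omega g$ as $\eta\to0$. So $n-1$ critical values turn like those of $g$. The last one, $c$, is a non-zero real constant times $\lambda^{-n}\omega^{n+1}(1+O(\eta))$, with an error which is small in $C^1$. Hence $\arg c$ increases outside $I$. On $I$ the value $c$ is close in direction to the real axis, and we apply Lemma \ref{lem:inner}. The arc is close to the segment $[0,\omega/\lambda]$.
\end{proof}

After a perturbation any monotone loop has such an interval $I$. With $\lambda=1$ the lemma gives a Markov stabilisation. It adds $1$ to both $n_+$ and $b_+$ or, with the opposite sign of $\alpha'$, to both $n_-$ and $b_-$. It does not change $\ell$.

\subsection*{A monotone loop for each fibred link}

A link is \emph{braided relative to} a fibred link if it is positively transverse to its pages. We use the following result of M.~Rampichini \cite[Theorem 3]{Ra} and B.~Bode \cite[Theorems 1.1 and 5.6]{B2}.

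\begin{theorem}\label{th:RB}
If a fibred link $L$ and an unknot $O$ are each braided relative to the other, then $L\cup O$ is isotopic to the union of a P-fibred braid and its axis.
\end{theorem}

For $x\in X$, the \emph{rotation loop} $t\mapsto e^{\ii nt}x(e^{-\ii t}z)$ has class $(nn_+,-nn_-,n_+n_-)$.

\begin{proposition}\label{prop:braid}
Every fibred link $L$ is the closure of a monotone loop, with $n_\pm\geq1$, whose class is congruent modulo $2$ to that of a trivial loop or to that of the rotation loop.
\end{proposition}

\begin{proof}
Let $\mu$ be the first Betti number of the page. We may assume $\mu>0$.

\emph{The axis.} Two opposite pages $\Sigma,\Sigma'$ form a Heegaard surface $\mathcal S$ of genus $\mu$, which is standard by \cite{W}. So the complement in $\mathcal S$ of a small disc of $\Sigma'$ is the union of a disc $\Delta$ and of $\mu$ interlaced pairs of bands, placed as follows: $\Delta$ is a page of the open book of the unknot $O=\partial\Delta$, one band of each pair lies in a second page, and the other in a third page.

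We may assume that $L$ meets the bands in arcs parallel to their cores. Each component of $L$ is essential in $\mathcal S$, so it meets $O$. Write $2n$ for the number of points of $L\cap O$. They cut each of $L$ and $O$ into arcs lying in pages of the open book of the other. This is a mutual arc presentation in the sense of \cite{BH}.

Separate the two links at each of these points so as to create a positive crossing, as in the threading of \cite{Mo}. There each link turns positively around the other. After a small tilt of the arcs, each is braided relative to the other. Theorem \ref{th:RB} gives a monotone loop of degree $n$.

\emph{The signs.} Let a link be braided relative to an open book. Count the tangencies of a Seifert surface with the pages, with weight $+1$ for a saddle and $-1$ for a centre, and with a further sign $-1$ when the orientations disagree. The result is, up to sign, a relative Euler number of the fibration by punctured pages. It therefore depends only on the isotopy class of the union of the link and the binding. For $L$ relative to $O$ it equals $b_+-b_-$. For $O$ relative to $L$ it equals $n_+-n_-$.

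We compute these numbers on $\Sigma$ and on $\Delta$. Before the separation, each of these surfaces is cut by $n$ arcs of the other binding into pieces which lie in pages. Afterwards, the tangencies occur inside the pieces. On a piece $C$ bordered by $k$ of the arcs, the sublevel sets of the page angle grow from $k$ discs to a deformation retract of $C$. So $C$ contributes $\pm(k-\chi(C))$, according to its orientation.

Orient $\mathcal S$ like $\Delta$. Let $\delta=\pm$ compare the orientations of $\Sigma$ and $\mathcal S$. In both counts the pieces of $\Delta\cap\Sigma$ have the sign $\delta$, and their total weight is $n-\chi(\Delta\cap\Sigma)$. All other pieces have the sign $-\delta$, since two pages meeting along a binding induce opposite orientations on their union. The total weights are $n-\chi(\Sigma)=b_++b_-$ and $n-1=n_++n_-$. Hence
$$b_\delta=n-\chi(\Delta\cap\Sigma)=n_\delta .$$
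Put $\mu_\pm=b_\pm-n_\pm$, so that $\mu_++\mu_-=\mu$. By exchanging the roles of $\Sigma$ and $\Sigma'$ we obtain both $(\mu_+,\mu_-)=(\mu,0)$ and $(\mu_+,\mu_-)=(0,\mu)$.

\emph{The parity of $\ell$.} For $k\gg1$ the map $\Gamma(u,re^{\ii t})=r^{kn}g_t(u/r^k)$ is a weighted cone over the open book. By \cite{Ru}, the Hopf invariant of the self-dual part of $d\Re\Gamma\wedge d\Im\Gamma$ depends only on $L$. Up to a constant linear change, this part is
$$\big(|\Gamma_u|^2+|\Gamma_v|^2-|\Gamma_{\bar v}|^2,\ 2\Gamma_u\overline{\Gamma_{\bar v}}\big)\in\Rr\times\Cc .$$
It points in the direction $(-1,0)$ exactly along the closed braid $\{p_-=0\}$, which is smooth for generic $g$. The function $p_-$ defines the Seifert framing of this braid. So the Hopf invariant is, up to sign, the winding number of $p_+\overline{\Gamma_{\bar v}}$ along it. There $2\bar v\,\Gamma_{\bar v}/\Gamma=kn+\ii\dot g/g$ has positive real part, so the winding number is $\ell+b_--n_-$. Thus $\ell+\mu_-\bmod2$ depends only on $L$.

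\emph{Conclusion.} Stabilisations preserve $\mu_\pm$ and $\ell$, and allow us to choose $n_\pm\geq1$ with any parities.

If $\mu$ is even, then $\mu_\pm$ are even. For $\ell$ even the class is congruent to that of a trivial loop. For $\ell$ odd take $n_\pm$ odd; then our loop and the rotation loop both have class $(1,1,1)$ modulo $2$.

If $\mu$ is odd, then $\ell$ is even for one of the two choices of $\delta$. Take $n_\pm\equiv\mu_\pm \pmod 2$. Then our loop and the rotation loop both have even class.
\end{proof}

\section{Restoring the antipodal symmetry}\label{sec:sym}

Fix a loop $g$ as in Proposition \ref{prop:braid}. For any loop $e$ put $\sigma e(t)=e(t+\pi)^*$. A \emph{word} is a finite sequence $W=(g_1,\dots,g_F)$ of monotone loops. It \emph{represents} $L$ if one of its loops closes to $L$ and all the others are trivial.

A permutation $\varphi$ is \emph{valid} for $W$ at the time $t$ if $g_i$ and $\sigma g_{\varphi(i)}$ have the same germ at $t$ for all $i$. In that case $\varphi^{-1}$ is valid at $t+\pi$.

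\subsection*{Valid permutations}

\begin{lemma}\label{lem:tile}
Some word representing $L$ has a valid permutation at every time.
\end{lemma}

\begin{proof}
We work in $\Ss^1\times X$, with the involution $\iota(t,x)=(t+\pi,x^*)$, and identify paths with their graphs. An \emph{edge} is a monotone path which follows $V$ near its two ends. In the free abelian group on the edges, let $\mathcal U$ be the subgroup generated by the trivial loops, written as sums of consecutive edges. By Lemma \ref{lem:triv}, two paths of edges with the same ends, contained in a small set, are congruent modulo $\mathcal U$.

The involution $\iota$ is homotopic to the identity, and the rotation loop has the form $z+\iota z$ for a path $z$. By Proposition \ref{prop:braid} there are therefore singular chains $z$ and $Z$ with
$$g-ke-z-\iota z=\partial Z,$$
where $e$ is a trivial loop and $k\in\{0,1\}$.

Work in a compact $\iota$-invariant neighbourhood of these chains. Choose $a>0$ small, and for $y=(t,x)$ put $y^+=(t+a,\Psi_ax)$. If $y'$ is close enough to $y$, it can be joined to $y^+$ by an edge close to the orbit of $y$. Put
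$$[y',y]=(y'\to y^+)-(y\to y^+).$$

Consider a cycle made of such edges and of edges contained in a tiny neighbourhood of $y$, with all vertices close to $y$ or to $y^+$. It lies in $\mathcal U$. Indeed, join every vertex to $y^{++}$; then each edge is congruent to the difference of the joins of its two ends. Consequently, modulo $\mathcal U$, the symbol $[y',y]$ is well defined, commutes with $\iota$, vanishes on the boundaries of tiny triangles, and equals any tiny edge from $y'$ to $y$.

Subdivide all chains finely, and modify $g$ and $e$ so that they follow $V$ near the vertices. Applying the symbol gives
$$g+\sum_j\pm e_j=z'+\iota z',$$
with $e_j$ trivial loops and $z'$ a combination of edges. For each minus sign add $e_j+\sigma e_j$ to both sides. We obtain a word representing $L$ whose multiset of edges is $\iota$-invariant. The germ of a loop at any time is determined by the edge which passes or starts at that time, and the lemma follows.
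\end{proof}

An \emph{arrangement} is a finite set $P$ of real polynomials in $r$, numbered so that $P_1(r)<\dots<P_F(r)$ for small $r>0$. Its \emph{opposite} $P^\op$ is the set of the $P_i(-r)$. Let $\varphi_P(i)$ be the rank of $P_i(-r)$ in $P^\op$.

The arrangements $r^2P\cup(1+r^2P')$ and $r^2P\cup(r+r^2P')$ place $\varphi_P$ and $\varphi_{P'}$ side by side, the second one exchanging the two blocks. Hence every \emph{separable} permutation, that is, every permutation built by these two operations, is of the form $\varphi_P$.

\begin{lemma}\label{lem:sort}
Some word representing $L$ has a valid separable permutation at every time.
\end{lemma}

\begin{proof}
Take $W$ as in Lemma \ref{lem:tile}. Cover $\Ss^1$ by short open intervals $J_j$ on each of which one permutation is valid. Fix $j$. By Lemma \ref{lem:triv} there is a word $Z_0$ of trivial loops which equals $W$ on $J_j$. Successive transpositions of adjacent loops give words $Z_1,\dots,Z_a$ with $Z_a=\sigma W$ on $J_j$. Put
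$$N_j=(\sigma Z_0,Z_0,\dots,\sigma Z_a,Z_a),\qquad\text{so that}\qquad \sigma N_j=(Z_0,\sigma Z_0,\dots,Z_a,\sigma Z_a).$$

Consider the word $(W,N_1,N_2,\dots)$. On $J_j$, send $W$ to the first block of $\sigma N_j$, send each block of $N_j$ to the block of $\sigma N_j$ in the next position, and send the last block to $\sigma W$. Inside each block this takes at most one adjacent transposition. For $k\neq j$, send $N_k$ to $\sigma N_k$ by exchanging adjacent blocks.

This permutation is valid on $J_j$. It is separable: one exchanges $W$ with $(N_1,\dots,N_{j-1})$, and then moves the last block of $N_j$ in front of everything that precedes it.
\end{proof}

\subsection*{Diagrams}

The polynomial $P_i$ will give the position of the $i$-th braid on the real line. It must vary with $t$, and we allow two kinds of accidents, both of which can be resolved algebraically.

\begin{definition}
A \emph{diagram} consists of a finite set $T=T+\pi\subset\Ss^1$ and of arrangements $P(t)$, $t\notin T$, of bounded degree and smooth in $t$. We require that $P(t+\pi)=P(t)^\op$ and that the orders at $r=0$ of the differences $P_i-P_j$ be locally constant. Near one point $t_0$ of each antipodal pair in $T$, the members of $P(t)$ must be polynomials in $r$ and $\tau=\pm\sin(t-t_0)$, of one of the following two forms.

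\emph{Collision.} Each difference is $r^a\tau^b$ times a polynomial which does not vanish at $r=\tau=0$. A member is \emph{active} if $b>0$ for one of its differences. All active members are said to be \emph{tied}.

\emph{Exchange.} There are arrangements $\Pi$ and $Y$ (the latter possibly empty), a polynomial $c(r)$, an integer $k$, and $s_0>0$ so small that the $\Pi_i(s)$ are distinct for $0<|s|\leq s_0$. The members are
\begin{equation}\label{eq:exch}
c(r)+r^k\Big(w+w^2\big(-r/s+r^3\Pi_i(s)\big)\Big)\qquad\text{and}\qquad c(r)+r^kw^2Y_j(r),
\end{equation}
where $(w,s)$ is $(\tau,\pm s_0)$ or $(-\tau,\pm r)$, together with polynomials independent of $\tau$ which differ from $c$ at an order $\leq k$. The four members with the same $i$ are \emph{tied}.
\end{definition}

In both cases the sets of tied indices are the same on the two sides of $t_0$. The diagram \emph{carries} a word if $\varphi_{P(t)}$ is valid at every $t\notin T$, and if loops with tied indices have the same germ at the corresponding $t_0$.

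\begin{proposition}\label{prop:diagram}
Some word representing $L$ is carried by a diagram.
\end{proposition}

\begin{proof}
We first allow the carrying conditions to fail on finitely many disjoint antipodal pairs of short closed intervals, called \emph{bad}. A bad interval $I$ must have its ends outside $T$ and contain no exchange, and the two permutations at its ends must be valid on the whole of $I$. Call an index active if it is active at some collision in $I$.

We say that $I$ has \emph{depth} $d\geq1$ if, for some interior time $t_0$, the points $g_i(t_0)$ with $i$ active are joined to a common point by chains of length $d$. It has depth $0$ if the active loops agree on $I$. In that case the carrying conditions do hold on $I$, since $\varphi_{P(t)}(i)$ is constant for $i$ not active. Every bad interval has some depth. So it suffices to construct one such diagram, and then to lower the depths.

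\smallskip
\emph{A first diagram.} Take $W$ as in Lemma \ref{lem:sort}. Cut $[0,\pi]$ into $2\nu+1$ intervals, with arrangements $P^1,\dots,P^{2\nu+1}$ whose permutations are valid near these intervals. Choose a trivial loop $e$. Add $\nu F$ copies of $\sigma e$ on the left of $W$ and $\nu F$ copies of $e$ on the right.

On the $j$-th interval use the arrangement $\bigcup_{|k|\leq\nu}(kr+r^2P^{j_k})$, where $j_0=j$ and the $j_k$ run through all the indices. Its permutation reverses the blocks and is valid. On $[\pi,2\pi]$ use the opposite arrangements.

Any two of these arrangements are related by a bijection which preserves the orders of all differences. We connect consecutive ones inside a short bad interval. A class of members which agree modulo $r^k$ splits into classes modulo $r^{k+1}$, distinguished by their coefficients of $r^k$. Move these coefficients one at a time to their final values, in such a way that only two of them meet at a time, with difference $\tau$. Then replace $r$ by $\vartheta(t)r$, where $\vartheta=\tau^2$ near each meeting, $\vartheta>0$ elsewhere, and $\vartheta=1$ near the ends of the interval. Each meeting becomes a collision.

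\smallskip
\emph{Lowering the depth: the new loops.} Let $J$ be a bad interval of depth $d\geq1$, with time $t_0$. Let $P^-$ and $P^+$ be the arrangements at its ends. Take two copies of $\{1,\dots,F\}$, the \emph{upper} indices $i$ with loops $g_i$ and the \emph{lower} indices $j$ with loops $\sigma g_j$. Identify each upper index $i$ with the lower indices $\varphi_{P^-}(i)$ and $\varphi_{P^+}(i)$. The loops in one equivalence class agree on $J$.

Fix $t_1>t_0$ in the interior of $J$. For each class choose a trivial loop which has the germ of that class at $t_0$. If the class contains an active index, choose it so that at the time $t_1$ it passes through the next point of the chain, following $V$ there.

Let $I\ni t_0$ and $I'\ni t_1$ be small disjoint intervals on which these germ conditions hold. By a change of time inside $J$, which is a translation near the collisions, we may assume that $P(t)=P^-$ before $I$ and $P(t)=P^+$ after $I$.

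\smallskip
\emph{Lowering the depth: the new diagram.} A \emph{pair} with centre $c\in\Rr$, width $\gamma>0$ and shape $\Pi$ is the arrangement
$$cr+\gamma r\big(-r/s+r^3\Pi_i(s)\big),$$
where $s=\pm r$ for an \emph{odd} pair and $s=\pm s_0$ for an \emph{even} pair. It consists of a block $A$ (sign $+$) followed by a block $B$ (sign $-$). The permutation of an even pair is the identity. That of an odd pair exchanges the two blocks, by $\varphi_\Pi$ and $\varphi_\Pi^{-1}$. Linear interpolation deforms an even pair into an even pair of any other shape without accident.

The new diagram has a central block $A_1$ and five blocks $B_1,A_2,B_2,A_3,B_3$ on its right. The five blocks on its left are, at the time $t$, the opposites of the right blocks at the time $t+\pi$. Outside $J\cup(J+\pi)$ we put $A_1=r^4P(t)$. Outside $J$ the right blocks are at rest:
\begin{itemize}
\item $B_1=2r+r^4(P^-)^\op$;
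\item $(A_2,B_2)$ is the even pair with centre $4$, width $1$ and shape $P^-$;
\item $(A_3,B_3)$ is the odd pair with centre $7$, width $1$ and shape $P^+$.
\end{itemize}
At the beginning of $J$, the blocks $(A_1,B_1)$ form an odd pair of shape $P^-$. By moving centres and widths, an odd and an even pair of the same shape can be brought into the form \eqref{eq:exch}, with $k=1$. After the exchange they have traded places. During $J$ we do the following, the first three steps inside $I$.
\begin{enumerate}
\item Exchange pairs 1 and 2. Pair 1 becomes even, and pair 2 becomes odd of shape $P^-$.
\item Deform pair 1 into the even pair of shape $P^+$.
\item Exchange pairs 1 and 3, with pair 2 in the role of $Y$, and restore the centres and widths. Pair 1 is now odd of shape $P^+$.
\item During $I'$, keep $A_1=r^4P^+$. Let $B_1$ run backwards through the arrangements $2r+r^4P(t)^\op$, $t\in I$. At the same time let the shape of pair 2 run forwards through the $P(t)$, $t\in I$. Both changes of time are isometries near the collisions, and we make the two motions alternate so that their collisions occur separately.
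\item Exchange pairs 2 and 3, and return to the rest positions.
\end{enumerate}
The motion of $A_1$ during $J+\pi$ is defined by symmetry.

Give $A_1$ the old word. Regard the positions in $A_2,A_3$ as upper indices and those in $B_1,B_2,B_3$ as lower indices, and give each the trivial loop of its class. Give the left blocks the images under $\sigma$ of these loops, placed according to the permutation at rest. The new word represents $L$.

Outside $I'$, all the permutations and ties used during $J$ respect the classes. They relate an old loop to a new one only during $I$, where these agree. So the carrying conditions hold on $J\setminus I'$.

The interval $I'$ is bad. Its active loops are new loops belonging to classes of old active indices, so it has depth $d-1$. The depths of the other bad intervals are unchanged.
\end{proof}

\section{A polynomial with real roots}\label{sec:hyp}

Fix a diagram as in Proposition \ref{prop:diagram}. After a translation of time we may assume $0\notin T$. From now on $\iota(r,t)=(-r,t+\pi)$, and estimates are for $r\to0^+$, uniformly in $t$.

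\begin{proposition}\label{prop:frame}
Let $k_1,\dots,k_F$ be smooth vector-valued functions on $\Ss^1$. Assume that tied functions have the same germ, and that $k_{\varphi_{P(t)}(i)}(t+\pi)=k_i(t)$ up to a fixed sign on each coordinate. Then there are:
\begin{itemize}
\item an $\iota$-invariant $q\in\Rr[r,\cos t,\sin t]$, positive for small $r\neq0$;
\item polynomials $H(u)$ and $\kappa(u)$ with coefficients in $\Cc[r,\cos t,\sin t,1/q]$, where $H$ is real, monic of degree $F$ and $\iota$-invariant, and $\kappa$ is vector-valued and $\iota$-invariant up to the same signs;
\item a function $\Lambda(r,t)$ with $r^{-2}\leq\Lambda\leq r^{-C}$.
\end{itemize}
For small $r>0$ the roots $U_1<\dots<U_F$ of $H$ are real and simple. With $\kappa_i=\kappa(U_i)$, and with $\Omega$ denoting $q$ or any $|U_i-U_j|$, $i\ne j$, they satisfy:
\begin{enumerate}
\item $r\partial_r\log\Omega=O(1)$ and $\partial_t\log\Omega=O(\Lambda)$, while $U_i$ and its first derivatives are $O(r^{-C})$;
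\item $\kappa_i(r,\cdot)$ lies in any prescribed $C^1$-neighbourhood of $k_i$, and $\Lambda\,r\partial_r\kappa_i\to0$;
\item near $t=0$ and $t=\pi$, the $U_i$ and $\kappa_i$ are analytic up to $r=0$ and $\Omega$ is a power of $r$ times a unit; moreover $\kappa_i(0,t)=k_i(t)$ for $t=0,\pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
We encode roots $U_i$ with values $\kappa_i$ by the pair
$$\mathbf H=\Big(\prod_i(u-U_i),\ \sum_i\kappa_i\prod_{j\neq i}(u-U_j)\Big).$$
Then $\kappa$ is the second polynomial divided by $H'$ modulo $H$, and we include the discriminant of $H$ in $q$. Choose integers $1\ll M\ll M'$ with $M$ even, and put $\rho=r^M$.

\smallskip
\emph{Away from $T$.} Continue the members of the diagram through $T$ as polynomials in $(r,\tau)$. They form a finite covering of $\Ss^1$, with an involution lifting $t\mapsto t+\pi$. Because of the ties, the $k_i$ define a smooth function on this covering. Agreement modulo $r^{j+1}$ defines an intermediate covering, on which the coefficient of $r^j$ is a smooth function.

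Approximate all these functions in the $C^\infty$ topology by trigonometric polynomials, in the variable $t/d$ on a component of degree $d$. Do so equivariantly, keeping the $M'$-jets over $T\cup\{0,\pi\}$. Each difference of two members remains locally $r^a\tau^b$ times a unit, with $b=0$ away from $T$. The corresponding pair $\mathbf H^\infty$ is symmetric in the members, so its coefficients lie in $\Cc[r,\cos t,\sin t]$.

\smallskip
\emph{The model of an exchange.} In \eqref{eq:exch}, let $(w,s)$ run instead through the four real solutions of
$$w^2=\tau^2+\rho^2,\qquad 2s^2=(1+\tau/w)\,s_0^2+(1-\tau/w)\,r^2 .$$
For $\rho=0$ these are the original values. For $r>0$ we have $w\neq0$ and $r\leq|s|\leq s_0$, so the members are distinct when $(r,\tau)$ is small. The logarithms of $|w|$, of $1\pm\tau/w$ and of $|s|$ have bounded derivatives with respect to $r\partial_r$. By \eqref{eq:exch}, the same holds for the differences of the members.

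\smallskip
\emph{The model of a collision.} Take the monic polynomial whose roots are the active members, and apply to it $F$ times the operator $1-\rho\,\partial_u$ of W.~Nuij \cite{N}. The roots stay real, move by $O(\rho)$, and become simple, even for $\tau=0$.

We check that each application preserves the bound on $\xi\log|U_i-U_j|$, where $\xi=r\partial_r$. By continuity we may assume $\tau\neq0$. A new root $x$ satisfies $\sum_j(x-U_j)^{-1}=\rho^{-1}$. Let $U_k$ be the nearest old root, at distance $d$, so that $\rho^{-1}\leq F/d$. We have
$$\xi(x-U_j)=\xi(x-U_k)+O(|x-U_j|).$$
Differentiating the equation gives $\xi(x-U_k)\sum_j(x-U_j)^{-2}=O(1/d)$. Hence $\xi(x-U_j)=O(|x-U_j|)$ for all $j$. Two new roots are separated by an old one, so the bound holds for their difference.

\smallskip
In both models, give the $i$-th root as value a trigonometric polynomial with the $M'$-jet of $k_i$ at $t_0$, the same one for tied indices. The resulting pair $\mathbf H^{t_0}$ is rational in $r,\cos t,\sin t$. Its denominators are products of $\tau^2+\rho^2$ and of the product of the two values of $s^2$. At $t_0+\pi$ we use the image of this model under $\iota$.

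\smallskip
\emph{Gluing.} Put
$$\mathbf H=\mathbf H^\infty+\sum_{t_0\in T}\theta_{t_0}\big(\mathbf H^{t_0}-\mathbf H^\infty\big),\qquad \theta_{t_0}=\frac{r^{2M'}}{r^{2M'}+(1-\cos(t-t_0))^{M'}} .$$
Let $\delta$ be the distance from $t$ to $T$. The estimates below include first derivatives.

If $\delta\geq r^{1/2}$, all the $\theta_{t_0}$ are $O(r^{M'-1})$. If $r^2\leq\delta\leq r^{1/2}$, the nearest model differs from $\mathbf H^\infty$ by $O(r^{M-C})$, with $C$ independent of $M$. In both ranges $\mathbf H=\mathbf H^\infty+O(r^{M-C})$, and the roots of $\mathbf H^\infty$ are at least $r^C$ apart. We take $\Lambda=r^{-2}$ there.

If $\delta\leq r^2$, then $\mathbf H=\mathbf H^{t_0}+O(r^{M'-C(M)})$. By the \L ojasiewicz inequality, the roots of the model are at least $r^{C(M)}$ apart. We take for $\Lambda$ a power of $r$ depending only on $M$.

In each range, the roots and their values therefore agree with those of the comparison pair, up to errors which are negligible compared with the gaps and with $1/\Lambda$. The values of the comparison pair depend on $t$ alone. This proves (1) and (2), the bounds for the explicit denominators being immediate. Near $t=0,\pi$ the difference $\mathbf H-\mathbf H^\infty$ is analytic and divisible by a high power of $r$, so (3) follows from Hensel's lemma.
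\end{proof}

\section{The semiholomorphic polynomial}\label{sec:poly}

We place a very small copy of the braid $g_i$ at the point $U_i$. To connect these copies, each receives an extra strand. This strand lies on its right when $\sin t>0$ and on its left when $\sin t<0$, and it is handed over to the neighbouring copy when $\sin t$ changes sign.

\subsection*{Construction}

Put $m=n+1$, $N=mF+1$ and $\lambda=\sin t$. After a symmetric perturbation of the loops, there is an interval $I\subset(0,\pi)\setminus T$ on which each $g_i$ has distinct non-real critical values. Choose a $C^1$-small $\pi$-periodic function $\alpha$ with $\alpha(0)=0$, and with $\alpha'>0$ outside the interiors of $I$ and $I+\pi$.

Let $G_i$ be given by Lemma \ref{lem:strand}, written in the variable $z=y-\ii\alpha/(m\lambda)$. Then
\begin{equation}\label{eq:G}
G_i(z,t)=z^m\Big(\lambda-\frac1z+\sum_{j=2}^mk_{ij}(t)z^{-j}\Big),\qquad k_{i2}(0)=-\ii\beta,
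\end{equation}
where $\beta=n\alpha'(0)/m>0$. On $I$ we keep this form by translating the modified polynomial. On $I+\pi$ we define the modification by the identity
$$k_{\varphi_{P(t)}(i),j}(t+\pi)=(-1)^{j+1}k_{ij}(t),$$
which already holds at the other times.

At the critical points of $G_i$ we have $G_i\neq0$, and $|\partial_t\arg G_i|$ is bounded below. This is stable under $C^1$-small changes of the $k_{ij}$. For the bounded critical points it follows from compactness. For the one which escapes to infinity as $\lambda\to0$, note that $\lambda^n$ times its critical value is a non-vanishing analytic function of $\lambda$ and the $k_{ij}$ near $\lambda=0$.

Apply Proposition \ref{prop:frame} to the $k_i=(k_{i2},\dots,k_{im})$, with a neighbourhood so small that this property and the braids are preserved. Choose integers
$$1\ll A\ll p\ll K,\qquad A \text{ and } K\text{ odd}.$$
Replace $U_i$ by $r^AU_i$, and change $H$ and $\kappa$ accordingly. With $a$ a fixed large integer, put
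\begin{gather*}
Q=r^Kq^a(r^{2p}+\lambda^{2p})^a,\qquad \epsilon=r^E,\qquad E=2KN+2p,\\
\psi=-\frac{\lambda^{2p-1}\cos t}{r^{2p}+\lambda^{2p}},\qquad B(u)=m(u+\lambda)H'(u)+H(u).
\end{gather*}
Let $D(u)$ be the remainder of $\frac1m\psi\,Q^{2N}(u+\lambda)^2H^{2m+1}$ on division by $B$. Let $\tilde U_i$ be the root of $H+\ii D$ near $U_i$, and put $z_i=(u-\tilde U_i)/\epsilon$. Writing $\kappa^j$ for the coordinates of $\kappa$, we define
$$f_0=\prod_{i}(u-\tilde U_i)^m\cdot\bigg(u+\lambda-\ii\beta\epsilon\cos t+\sum_i\Big(-\frac1{z_i}+\sum_{j=2}^m\kappa^j(\tilde U_i)z_i^{-j}\Big)\bigg)$$
and
$$f=Q^Nf_0(u/Q).$$

The function $f_0$ is a monic polynomial of degree $N$ in $u$, symmetric in the $\tilde U_i$. It is multiplied by $(-1)^N$ under $(u,r,t)\mapsto(-u,-r,t+\pi)$, and $Q$ is $\iota$-odd. For $a$ large, depending only on the data of Proposition \ref{prop:frame}, the factor $Q$ clears all denominators.

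So the non-leading coefficients of $f$ are combinations of monomials $r^je^{\ii kt}$ with $j\equiv k\pmod2$. Here $|k|$ is bounded independently of $K$, and $j$ tends to infinity with $K$. Hence $f\in\Cc[u,v,\bar v]$, $f(u,0)=u^N$, and $df(0)=0$.

\subsection*{The critical point is isolated}

Write
$$\{x,y\}=r\partial_rx\,\partial_ty-r\partial_ry\,\partial_tx,\qquad \mathcal J=\{\log|f|,\arg f\}.$$
The map $f$ is a submersion wherever $\partial_uf\neq0$. It remains to prove the following.

\begin{proposition}\label{prop:isol}
For small $r>0$, at every zero of $\partial_uf$ we have $f\neq0$ and $\mathcal J\neq0$.
\end{proposition}

\begin{proof}
At such a point, derivatives in $(r,t)$ may be computed with $u$ fixed, with any affine function of $u$ fixed, or along the critical point when it is simple. We work in the coordinate of $f_0$. Below, exponents $C$ are independent of $A,p,K$, and exponents $C_A$ are independent of $p,K$. Error terms containing these exponents are also valid for first derivatives.

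\smallskip
\emph{Case 1: critical points coming from the $G_i$.} For $|z_i|=O(r^{-2})$ we have
$$Q^Nf_0=Q^N\epsilon^mH'(U_i)^m\big(G_i^\kappa(z_i)+O(r^{A-C})\big),$$
where $G_i^\kappa$ is \eqref{eq:G} with $\kappa_i$ in place of $k_i$. If $|\lambda|\geq r^2$, each of the $n$ critical points of $G_i^\kappa$ gives one of $f_0$. If $|\lambda|\leq r^2$, each of the $n-1$ bounded ones does.

At these points $f\neq0$, $|\partial_t\arg f|$ is bounded below, and by Proposition \ref{prop:frame}
$$r\partial_r\log|f|\geq1,\qquad r\partial_r\arg f=o(1/\Lambda),\qquad\partial_t\log|f|=O(\Lambda).$$
So $\mathcal J\neq0$.

\smallskip
\emph{Case 2: the other $F$ critical points, when $|\lambda|\geq r^2$.} They lie near the roots $w$ of $B$, which are the critical points of $(u+\lambda)H^m$ other than the $U_i$. These roots are real and simple, at distance at least $r^{C_A}$ from the $U_i$ and from $-\lambda$. There is one between any two consecutive $U_i$, for which $w+\lambda\sim\lambda$, and one more, for which $w+\lambda\sim\lambda/N$.

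Put $c_0=Q^N(w+\lambda)H(w)^m$, so that $mD(w)/H(w)=\psi c_0^2$. Expanding to first order, the critical value $c$ of $f$ satisfies
$$\log\frac c{c_0}=\ii\psi c_0^2+\ii h-\frac{\epsilon H'(w)}{(w+\lambda)H(w)}+O(\delta^2r^{-C_A}),$$
where $h=-\beta\epsilon\cos t/(w+\lambda)$ and $\delta=\epsilon+Q^{2N}$. Since $\{\log|c_0|,c_0^2\}=0$, we get
\begin{equation}\label{eq:J2}
\mathcal J=\{\log|c_0|,h\}+c_0^2\,\{\log|c_0|,\psi\}+O(\delta^2r^{-C_A}).
\end{equation}
This cancellation is the purpose of $D$, because $|c_0|$ varies violently near $T$.

Let $U_i$ be the nearest root to $w$, so that $|U_j-U_i|\leq2|w-U_j|$. Differentiate $\log|c_0|$ with $w-U_i$ fixed. Proposition \ref{prop:frame} gives $r\partial_r\log|c_0|\geq1$ and $\partial_t\log|c_0|=O(\Lambda)$. It also gives a constant $\lambda_0>0$ such that, for $|\lambda|\leq\lambda_0$, the derivative $\partial_t\log|c_0|$ is $O(1/|\lambda|)$ and has the sign of $\cot t$.

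For $|\lambda|\leq\lambda_0$, the function $h$ and its derivatives are asymptotic to those of a positive multiple of $-\epsilon\cot t$. Both terms of $\{\log|c_0|,h\}$ are then positive, and the first is at least a constant times $\epsilon$. For all $\lambda$, this bracket is $O(\epsilon r^{-C_A})$.

Next, $\psi=-(1-\Theta)\cot t$ with $\Theta=r^{2p}/(r^{2p}+\lambda^{2p})$. For $|\lambda|\geq R_0r$, with $R_0$ a large constant, we have $\partial_t\psi\geq1/(2\lambda^2)$ and $r\partial_r\psi=O(\Theta/|\lambda|)$. There the second term of \eqref{eq:J2} is positive, and at least $Q^{2N}r^{C_A}$. For all $\lambda$, it is $O(Q^{2N}r^{-C_A})$.

We conclude in three ranges.
\begin{itemize}
\item If $|\lambda|\leq R_0r$, then $Q^{2N}=O(\epsilon r^{2p})$, and the first term dominates.
\item If $R_0r\leq|\lambda|\leq\lambda_0$, both terms are positive.
\item If $|\lambda|\geq\lambda_0$, then $\epsilon=O(Q^{2N}r^{2p-C})$, and the second term dominates.
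\end{itemize}
The error in \eqref{eq:J2} is negligible because $K$ is large. So $\mathcal J>0$.

\smallskip
\emph{Case 3: the other $2F$ critical points, when $|\lambda|\leq r^2$.} We treat $t$ near $0$. Near $\pi$ the signs of $\cos t$ and $k_{i2}$ both change, and the computation is the same. Put
$$R=H'/H,\qquad\Phi=u+\lambda-\epsilon R,\qquad f_1=H^m\Phi .$$
The function $\Phi$ has $F+1$ simple real zeros, all $O(r^2)$, which alternate with the $U_i$. So $f_1$ has a simple critical point $w$ in each of the $2F$ intervals between its consecutive distinct roots.

Let $U_i$ be the root of $H$ nearest to $w$, at distance $d$. The equation $(\log f_1)'(w)=0$ reads
$$mR(w)=-\Phi'(w)/\Phi(w).$$
It shows that the nearest roots of $f_1$ on the two sides of $w$ are at comparable distances from $w$. Therefore
$$S:=-(\log f_1)''(w)\asymp d^{-2},\qquad -R'(w)\asymp d^{-2},\qquad\Phi'(w)\asymp1+\epsilon d^{-2},$$
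and $Z:=|\Phi(w)|$ is at least a constant times $d\,\Phi'(w)$.

If $d$ is small compared with the gaps between the $U_j$, then $R(w)$ is close to $\pm1/d$. As $m>1$, the equation then gives $\epsilon/d=O(r^2)$. Otherwise $d\geq r^{C_A}$, and the same bound is clear. In both cases
$$\epsilon/d=O(r^2),\qquad Z=O(r^2),\qquad d\,|R(w)|\geq r^{C_A}.$$

Put
$$h=-\beta\epsilon\,\Phi'(w)/\Phi(w)=m\beta\epsilon R(w).$$
Here $\tilde U_j-U_j=O(\epsilon r^{2p-C_A})$ and $\kappa^2(\tilde U_j)=-\ii\beta+O(r)$. Since $\Phi'=1+\epsilon\sum_j(u-U_j)^{-2}$, on a disc $|u-w|\leq\delta d$, with $\delta$ now a small constant, we have
$$\log(f_0/f_1)=-\ii\beta\epsilon\,\Phi'/\Phi+O(r|h|).$$
So $f_0$ has one critical point in this disc. Its critical value $c$ and the value $c_1=f_1(w)$ satisfy
\begin{equation}\label{eq:c3}
\log(c/c_1)=\ii h+O(r|h|).
\end{equation}

To differentiate \eqref{eq:c3}, regard the data as independent complex parameters. With $\delta'\ll\delta$, let:
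\begin{itemize}
\item $\lambda$, $\epsilon$ and $U_j$ vary by $\delta'Z$, $\delta'\epsilon$ and $\delta'|w-U_j|$ respectively;
\item $\cos t$ and the $\kappa^k(\tilde U_j)$ vary by $r$;
\item the shifts $\tilde U_j-U_j$ vary by $\epsilon r^p$.
\end{itemize}
On the disc, $\Phi$ changes by a small fraction of $Z$ and $(\log f_1)'$ by a small fraction of $1/d$. By Rouch\'e's theorem the critical points persist. On this polydisc \eqref{eq:c3} remains valid, $\log c_1$ has bounded oscillation, and $h$ keeps its order of magnitude. So Cauchy's inequalities apply.

By translation invariance, the critical values depend on $\lambda$ and the $U_j$ only through $\lambda+U_i$ and the $U_j-U_i$. In $\mathcal J$ we may replace $r\partial_r$ by the field $\xi=r\partial_r+O(r^A)\,\partial_t$ which annihilates $\lambda+U_i$. By Proposition \ref{prop:frame}(3) and Cauchy's inequalities,
\begin{align*}
\xi\log|f|&=KN-E\epsilon R/\Phi+O(1), & \partial_t\log|f|&=(1+o(1))/\Phi,\\
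\xi\arg f&=E\epsilon\,\partial_\epsilon h+O(|h|), & \partial_t\arg f&=\partial_\lambda h+o(|h|/Z).
\end{align*}
Here $R$ and $\Phi$ are evaluated at $w$, and the constants in the two $O$-terms are independent of $K$ once $r$ is small. With $\zeta=\epsilon\partial_\epsilon+\epsilon R(w)\partial_\lambda$, this gives
$$\mathcal J=KN\,\partial_\lambda h-E\,\zeta h/\Phi+O(|h|/Z).$$

Differentiating $(\log f_1)'(w)=0$ gives $\partial_\lambda w=-\Phi'/(S\Phi^2)$ and $\zeta w=-\epsilon R'/(S\Phi)$. Hence
$$\partial_\lambda h=\frac{m\beta\epsilon\,|R'|\,\Phi'}{S\Phi^2}\asymp\frac{|h|}Z,\qquad-\frac{\zeta h}\Phi=\frac{\beta\epsilon\,\Phi'}{\Phi^2}+\frac{m\beta\epsilon^2R'^2}{S\Phi^2}>0 .$$
For $K$ large, $\mathcal J>0$.

\smallskip
Since $nF+F=(n-1)F+2F=N-1$, all zeros of $\partial_uf$ have been considered.
\end{proof}

\subsection*{The link}

\begin{proposition}\label{prop:link}
The link of $f$ at the origin is $L$.
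\end{proposition}

\begin{proof}
As $f(u,0)=u^N$, the link is the closure of the braid described by the roots of $f_0$ for a small fixed $r$.

For $|\lambda|\geq r^2$, there is one root near $-\lambda$. There are also $m$ roots near each $U_i$, which follow those of $G_i$ in the coordinate $z_i$. Outside $I$ and $I+\pi$, these form a copy of the braid $g_i$ together with an extra root at $\Re z_i\approx1/\lambda$.

For $|\lambda|\leq r^2$ the copies of the $g_i$ persist. By Rouch\'e's theorem the other $F+1$ roots lie within $O(\epsilon)$ of the zeros of $\Phi$. These zeros alternate with the $U_i$, and are at distances much larger than $\epsilon$ from them.

Suppose the modifications on $I$ and $I+\pi$ were omitted. The braid would then consist of
$$x_0,\ g_1,\ x_1,\ g_2,\ \dots,\ g_F,\ x_F,$$
where the $x_i$ are single strands, and consecutive entries are separated at all times by vertical lines. Its closure would be a split union.

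The modification on $I$ joins $g_i$ to $x_i$ by a half-twisted band, and the one on $I+\pi$ joins $g_i$ to $x_{i-1}$. By Lemma \ref{lem:strand}, each splitting sphere is crossed by exactly one band, exactly once. So the link is a connected sum of the closures of the $g_i$ and of $F+1$ unknots. One summand is $L$ and all the others are unknots.
\end{proof}

\subsection*{Summary}

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:eq}]
Theorem \ref{th:main} follows from Propositions \ref{prop:isol} and \ref{prop:link}. It gives (1) $\Rightarrow$ (4) in Theorem \ref{th:eq}. The implication (4) $\Rightarrow$ (3) is clear, and (3) $\Rightarrow$ (1) is Milnor's theorem. Finally, (1) $\Rightarrow$ (2) is contained in Proposition \ref{prop:braid}, and (2) $\Rightarrow$ (1) holds because $\arg g$ extends over the axis of the braid.
\end{proof}

\begin{thebibliography}{22}

\bibitem{AK} S. Akbulut, H. King, All knots are algebraic. Comment. Math. Helv. 56 (1981), 339--351.

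\bibitem{BS} R. Benedetti, M. Shiota, On real algebraic links in $S^3$. Boll. Unione Mat. Ital. (8) 1-B (1998), 585--609.

\bibitem{B1} B. Bode, Constructing links of isolated singularities of polynomials $\Rr^4\to\Rr^2$. J. Knot Theory Ramifications 28 (2019), 1950009.

\bibitem{B2} B. Bode, Braided open book decompositions in $S^3$. Rev. Mat. Iberoam. 39 (2023), 2187--2232.

\bibitem{B3} B. Bode, All links are semiholomorphic. arXiv:2211.12329.

\bibitem{B4} B. Bode, Closures of $T$-homogeneous braids are real algebraic. arXiv:2211.15394.

\bibitem{BH} B. Bode, C.-S. Hsueh, Mutual arc presentations and braided open books. Preprint (2025).

\bibitem{BP} A. Bodin, A. Pichon, Meromorphic functions, bifurcation sets and fibred links. Math. Res. Lett. 14 (2007), 413--422.

\bibitem{L1} E. Looijenga, A note on polynomial isolated singularities. Indag. Math. 33 (1971), 418--421.

\bibitem{L2} E. Looijenga, The complement of the bifurcation variety of a simple singularity. Invent. Math. 23 (1974), 105--116.

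\bibitem{M} J. Milnor, Singular points of complex hypersurfaces. Annals of Mathematics Studies 61, Princeton University Press (1968).

\bibitem{Mo} H. R. Morton, Threading knot diagrams. Math. Proc. Cambridge Philos. Soc. 99 (1986), 247--260.

\bibitem{N} W. Nuij, A note on hyperbolic polynomials. Math. Scand. 23 (1968), 69--72.

\bibitem{Pa} S. Park, Knot holders for braided open books. arXiv:2612.44418.

\bibitem{Pe} B. Perron, Le n\oe ud ``huit'' est alg\'ebrique r\'eel. Invent. Math. 65 (1982), 441--451.

\bibitem{P} A. Pichon, Real analytic germs $f\bar g$ and open-book decompositions of the $3$-sphere. Internat. J. Math. 16 (2005), 1--12.

\bibitem{PS} A. Pichon, J. Seade, Fibred multilinks and singularities $f\bar g$. Math. Ann. 342 (2008), 487--514.

\bibitem{Ra} M. Rampichini, Exchangeable fibered links. J. Knot Theory Ramifications 10 (2001), 739--762.

\bibitem{Ru} L. Rudolph, Isolated critical points of mappings from $\Rr^4$ to $\Rr^2$ and a natural splitting of the Milnor number of a classical fibered link. Part I: Basic theory; examples. Comment. Math. Helv. 62 (1987), 630--645.

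\bibitem{W} F. Waldhausen, Heegaard-Zerlegungen der $3$-Sph\"are. Topology 7 (1968), 195--203.

\end{thebibliography}

\end{document}
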